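\documentclass[12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsfonts,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\title[Loop spaces over Cartan--Hadamard manifolds]{The Poincar\'e inequality on loop spaces over Cartan--Hadamard manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remarks}[equation]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\sfd}{\mathsf{d}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hE}{\mathsf{E}}
\newcommand{\hP}{\mathsf{P}}
\newcommand{\hQ}{\mathsf{Q}}
\newcommand{\hW}{\mathsf{W}}
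\newcommand{\one}{\mathbf{1}}
\newcommand{\pt}{/\!/}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\begin{abstract}
We settle the question whether non-positive curvature forces a Poincar\'e inequality for the Brownian bridge. On every Cartan--Hadamard manifold of bounded geometry the inequality holds, for all endpoints, when the duration of the bridge is short. It holds for all durations if the curvature is pinched negative or the space is symmetric. In general it fails: we construct a three-dimensional Cartan--Hadamard manifold of bounded geometry whose Brownian loops of duration one have no spectral gap.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

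Since the work of Gross \cite{Gross91} on loop groups, a basic problem of analysis on loop spaces has been to decide when the Brownian bridge on a simply connected manifold satisfies a Poincar\'e inequality. If the final point is left free, a bound on the Ricci curvature is enough, see Fang \cite{Fang94} and Capitaine, Hsu and Ledoux \cite{CHL97}. For pinned paths on a compact manifold there are logarithmic Sobolev inequalities with a potential term \cite{Gross91,GongMa98}, but Eberle \cite{Eberle02} showed that a stable closed geodesic can destroy the spectral gap.

Cartan--Hadamard manifolds are the natural class in which to expect a positive answer. The energy of paths is convex there, and its minimum is its only critical point. For real hyperbolic space, Aida \cite{Aida00} proved a logarithmic Sobolev inequality with an unbounded weight, from which Chen, Li and Wu \cite{CLW10} deduced the Poincar\'e inequality. Aida \cite{Aida15} then gave sufficient conditions on the heat kernel of a manifold with a pole, and verified them for a class of rotationally symmetric metrics. To the best of our knowledge the general case has remained open, even for universal covers of closed negatively curved manifolds.

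We show that, under bounded geometry, the answer depends on the duration $T$ of the bridge. The inequality always holds when $T$ is below a threshold determined by the dimension and the curvature bounds. It holds for every $T$ in pinched negative curvature and on symmetric spaces. It can fail for large $T$ in every dimension $n\ge3$.

Both the positive and the negative results come from comparing a Brownian bridge with the geodesic it approximates. A loop of length $L$ is pulled tight by a force of order $L/T^2$. Its small fluctuations feel the variations of the curvature and exert a force of order $L/T$. For small $T$ the first force wins at all large scales, and we prove this by cutting the loop into a number of short bridges proportional to $L$. For large $T$ the second force can hold arbitrarily long loops in place, although they are not geodesics.

The results are stated in Section \ref{sec-statement}. Section \ref{sec-bridges} collects the estimates on semiclassical bridges that we need. The Poincar\'e inequality is proved in Section \ref{sec-positive}, where the main step is Lemma \ref{lem-short}. The counterexample is built in Section \ref{sec-negative}, and Section \ref{sec-remarks} contains some comments.

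\section{Statement of the results}\label{sec-statement}

\subsection*{Setting}
Let $M$ be a Cartan--Hadamard manifold, that is, a complete simply connected smooth Riemannian manifold with sectional curvature $\sec\le0$. We denote by $n\ge2$ its dimension, by $\sfd$ its distance and by $\Rm$ its curvature tensor. We assume throughout that
\begin{equation}\label{eq-bg}
|\Rm|+|\nabla\Rm|\le K
\end{equation}
for some $K<\infty$.

\subsection*{Brownian bridge}
Let $p_t$ be the heat kernel of $\frac12\Delta$, let $X$ be the canonical process and let $\hW$ be the law of Brownian motion started at $x$. The bridge $\hP=\hP^T_{x,y}$ is the probability measure on continuous paths from $x$ to $y$, indexed by $[0,T]$, such that
\[
\hP=\frac{p_{T-t}(X_t,y)}{p_T(x,y)}\,\hW\qquad\text{on }\sigma(X_s,\,s\le t),\quad t<T.
\]
Its expectation is written $\hE$ or $\hE^T_{x,y}$. Loops correspond to $x=y$.

\subsection*{Gradient}
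A cylinder function is a function $F=f(X_{t_1},\dots,X_{t_k})$, where $0<t_1<\dots<t_k<T$ and $f$ is smooth and bounded with bounded gradient. Let $\pt_t$ be the stochastic parallel transport along $X$. For an absolutely continuous $h:[0,T]\to T_xM$ put
\begin{gather*}
D_hF:=\sum_i\langle\nabla_if,\pt_{t_i}h(t_i)\rangle,\\
|DF|:=\sup\big\{D_hF:\ h(0)=h(T)=0,\ \|h'\|_{L^2}\le1\big\}.
\end{gather*}
We say that $\hP^T_{x,y}$ satisfies a Poincar\'e inequality if, for some $C<\infty$ and all cylinder functions $F$,
\begin{equation}\label{eq-PI}
\Var_\hP(F)\le C\,\hE|DF|^2.
\end{equation}

\begin{theorem}\label{thm-positive}
Let $M$ be a Cartan--Hadamard manifold satisfying \eqref{eq-bg}. Then $\hP^T_{x,y}$ satisfies a Poincar\'e inequality for all $x,y\in M$ in each of the following cases:
\begin{enumerate}[(a)]
\item $T\le T_0$, where $T_0>0$ depends only on $n$ and $K$;
\item $T$ is arbitrary, $\sec\le-a^2$ for some $a>0$, and $\nabla^2\Rm$ is bounded;
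\item $T$ is arbitrary and $M$ is a symmetric space.
\end{enumerate}
\end{theorem}

The restriction on $T$ in (a) cannot be removed.

\begin{theorem}\label{thm-negative}
For every $n\ge3$ there are an $n$-dimensional Cartan--Hadamard manifold, on which $\Rm$ and all its covariant derivatives are bounded, and a point $o$ such that $\hP^1_{o,o}$ does not satisfy a Poincar\'e inequality.
\end{theorem}

\begin{corollary}
Let $N$ be a closed manifold with $\sec\le0$. There is $T_0>0$ such that every Brownian bridge on $N$ of duration $T\le T_0$, conditioned on any homotopy class, satisfies a Poincar\'e inequality. If $\sec<0$, or if $N$ is locally symmetric, this holds for all $T>0$.
\end{corollary}

\begin{proof}
The conditioned bridge is the projection of a bridge on the universal cover. Cylinder functions lift to cylinder functions with the same $|DF|$, so Theorem \ref{thm-positive} applies.
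\end{proof}

\begin{remarks}\
\begin{enumerate}[(a)]
\item On the manifold of Theorem \ref{thm-negative}, loops based at $o$ have a spectral gap for small $T$ and have none for $T=1$. By scaling the metric, the value $1$ can be replaced by any given duration.
\item The threshold $T_0$ does not depend on the endpoints. The constant in \eqref{eq-PI} may depend on $M$, $T$, $x$ and $y$.
\end{enumerate}
\end{remarks}

\section{Semiclassical bridges}\label{sec-bridges}

In this section $\hP$ is compared with a diffusion whose drift comes from a convex potential. The comparison goes back to Elworthy and Truman \cite{ET82}; see also \cite{Li17}.

\subsection*{Notations}
Fix $x,y,T$ and set
\[
r:=\sfd(\cdot,y),\qquad\varphi:=\frac{r^2}2,\qquad\psi:=\frac{\Delta\varphi-n}2,\qquad\rho:=1+\sup_{t<T}r(X_t).
\]
Let $\Theta$ be the Jacobian determinant of $\exp_y$, seen as a function on $M$. It satisfies $\langle\nabla\varphi,\nabla\log\Theta\rangle=2\psi$. The letter $g$ denotes either $0$ or $\frac12\log\Theta$. The second choice is allowed only when
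\begin{equation}\label{eq-theta}
\nabla\log\Theta\quad\text{and}\quad\Hess\log\Theta\quad\text{are bounded on }M.
\end{equation}
In this section, constants $C$ depend only on $n$, $K$, $\max(T,1)$ and, if $g\ne0$, on the bounds in \eqref{eq-theta}.

We shall need functions of the whole path. Call $(F,\Gamma)$ a \emph{test pair} if there are cylinder functions $F_m$, with $F_m$ and $|DF_m|$ uniformly bounded, such that $F_m\to F$ and $\limsup_m|DF_m|\le\Gamma$ almost surely. By dominated convergence and Fatou's lemma, \eqref{eq-PI} and the weighted inequalities below extend from $(F,|DF|)$ to test pairs. Test pairs can be multiplied by Leibniz' rule.

Let $\Phi$ be bounded and Lipschitz for the uniform distance between paths, and let $\lip\Phi(\omega)$ be the limit of its Lipschitz constants on balls shrinking to $\omega$. Then
\begin{equation}\label{eq-lip}
(\Phi,\sqrt T\lip\Phi)\quad\text{is a test pair.}
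\end{equation}
To see this, compose $\Phi$ with piecewise geodesic interpolation on finer and finer grids, and mollify. The interpolation is $1$-Lipschitz because $\sfd$ is convex, and $|h(t)|\le\sqrt T\|h'\|_{L^2}$ when $h(0)=0$.

\subsection*{Derivatives of the distance}

\begin{lemma}\label{lem-dist}
We have $\mathrm{Id}\le\Hess\varphi\le C(1+r)\mathrm{Id}$, $\ 0\le\psi\le Cr^2$ and $|\nabla\psi|\le C(1+r)^2$.
\end{lemma}

\begin{proof}
The first two bounds follow from Hessian comparison. For the third, let $\gamma:[0,1]\to M$ be the geodesic from $y$ to a point $z$, let $e,w\in T_zM$ be unit vectors, and let $E,J$ be the Jacobi fields which vanish at $0$ and equal $e,w$ at $1$. Then
\[
\Hess\varphi(e,e)=\int_0^1\big(|E'|^2-\langle\Rm(E,\gamma')\gamma',E\rangle\big)\,\dd s,
\]
and $E$ minimizes this integral among fields with the same boundary values. Since $\sec\le0$, we have $|E|,|J|\le1$ and $\int_0^1(|E'|^2+|J'|^2)\le C(1+r)$.

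Move $z$ in the direction $w$, and transport $e$ and $E$ in parallel along the resulting variation of $\gamma$. The integral remains an upper bound for $\Hess\varphi(e,e)$, with equality initially, so both have the same derivative. Hence
\[
|(\nabla_w\Hess\varphi)(e,e)|\le C\int_0^1\big(r|E'|+r|J'|+r^2\big)\,\dd s\le C(1+r)^2.
\]
Take the trace in $e$.
\end{proof}

\subsection*{Comparison with the Brownian bridge}
Let $\hQ$ be the law of the diffusion on $[0,T)$ started at $x$ with generator
\[
\frac12\Delta-\Big(\frac{\nabla\varphi}{T-t}+\nabla g\Big)\cdot\nabla.
\]
Put $q_t:=(2\pi t)^{-n/2}e^{-\varphi/t-g}$ and $U:=U_T$, where
\[
U_t:=\int_0^t\frac{\psi(X_s)}{T-s}\,\dd s\quad\text{if }g=0,\qquad
U_t:=\frac12\int_0^t(\Delta g-|\nabla g|^2)(X_s)\,\dd s\quad\text{otherwise.}
\]

\begin{proposition}\label{prop-rep}
The diffusion $\hQ$ does not explode, and the following hold.
\begin{enumerate}[(a)]
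\item $\log\hE_\hQ\exp\big((\rho-1)^2/(8T)\big)\le C\big(1+\sfd^2(x,y)/T\big)$.
\item The measures $\hP$ and $\hQ$ are equivalent, and $p_T(x,y)\,\hP=q_T(x)e^{-U}\hQ$.
\item With $g=0$, we have $q_T(x)e^{-C(1+\sfd^2(x,y))}\le p_T(x,y)\le q_T(x)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem-dist}, the process $(T+r^2(X_t))^{1/2}$ has drift at most $C/\sqrt T$ under $\hQ$. Its martingale part has quadratic variation at most $T$. Non-explosion and (a) follow from the exponential martingale inequality.

The function $m(t):=\hE_\hQ\varphi(X_t)$ satisfies $m'\le C(1+m)-2m/(T-t)$. As $\psi\le C\varphi$, Gronwall's lemma gives
\begin{equation}\label{eq-psi}
\hE_\hQ\frac{\psi(X_t)}{T-t}\le C\Big(1+\frac{\sfd^2(x,y)}T\Big).
\end{equation}
So $U$ is non-negative and integrable if $g=0$. In the other case it is bounded.

A direct computation shows that $(\partial_t+\frac12\Delta)q_{T-t}/q_{T-t}$ is the opposite of the integrand of $U$. By Girsanov's theorem, the density of $\hQ$ with respect to $\hW$ up to time $t$ is $q_{T-t}(X_t)e^{U_t}/q_T(x)$. If $F$ is bounded and depends on the path up to a time $s<t$, then
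\[
q_T(x)\,\hE_\hQ[Fe^{-U_t}]=\hE_\hW\Big[F\int_Mp_{t-s}(X_s,z)\,q_{T-t}(z)\,\dd z\Big].
\]
As $t\uparrow T$, the functions $q_{T-t}$ form an approximate identity at $y$, while $p_{t-s}$ stays bounded. The right-hand side therefore tends to $p_T(x,y)\hE F$, which proves (b). For (c), take $F=1$ and use $U\ge0$, Jensen's inequality and \eqref{eq-psi}.
\end{proof}

\subsection*{The damped gradient}
Set
\[
A_t:=\pt_t^{-1}\Big(\frac12\Ric+\frac{\Hess\varphi}{T-t}+\Hess g\Big)\pt_t.
\]
By Lemma \ref{lem-dist},
\begin{equation}\label{eq-A}
A_t\ge\Big(\frac1{T-t}-C\Big)\mathrm{Id},\qquad|A_t|\le\frac{C\rho}{T-t}.
\end{equation}
Define $|\widetilde DG|:=\sup\{D_hG:\ h(0)=0,\ \|h'+Ah\|_{L^2}\le1\}$. We use two standard facts about diffusions for which $A$ is bounded from below; see \cite{CHL97}, \cite[Chapters 2 and 4]{Wang14} and, for time-dependent generators, \cite{ChengThalmaier18}. The first is Bismut's formula. For a cylinder function $G$, which may also depend on $X_0$, the derivative with respect to the starting point in a direction $w$ is
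\begin{equation}\label{eq-bismut}
\nabla_w\hE_\hQ G=\hE_\hQ D_hG,\qquad\text{where }h'+Ah=0,\ h(0)=w.
\end{equation}
The second is that, for cylinder functions $G$,
\begin{equation}\label{eq-lsi}
\Ent_\hQ(G^2)\le2\,\hE_\hQ|\widetilde DG|^2,\qquad\Var_\hQ(G)\le\hE_\hQ|\widetilde DG|^2,
\end{equation}
where $\Ent_\hQ(Y)=\hE_\hQ[Y\log(Y/\hE_\hQ Y)]$. Only times bounded away from $T$ are involved, so the singularity of the drift plays no role. Recall why a lower bound on $A$ suffices. Parallel coupling bounds the gradient of the semigroup, so the local martingale given by Weitzenb\"ock's formula is a martingale. This gives \eqref{eq-bismut}, by induction on the number of times. The Clark--Ocone formula follows from the Markov property, and it implies \eqref{eq-lsi} as in \cite{CHL97}.

To compare the two gradients we use Hardy's inequality, following Aida \cite{Aida00}. If $h'+Ah=k$ and $h(0)=0$, then \eqref{eq-A} gives
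\begin{equation}\label{eq-hardy}
\frac{|h(t)|}{T-t}\le Cb(t),\qquad b(t):=\int_0^t\frac{|k(s)|}{T-s}\,\dd s.
\end{equation}
Here $\|b\|_{L^2}\le2\|k\|_{L^2}$ and $\|b\|_{L^1}\le\sqrt T\|k\|_{L^2}$. It follows that $\|h'\|_{L^2}\le C\rho\|k\|_{L^2}$ and $h(T)=0$. Thus
\begin{equation}\label{eq-damped}
|\widetilde DF|\le C\rho\,|DF|.
\end{equation}

\begin{lemma}\label{lem-one}
Take $g=0$.
\begin{enumerate}[(a)]
\item For every test pair,
\[
\Ent_\hQ\Big(F^2\frac{\dd\hP}{\dd\hQ}\Big)\le C\,\hE\big[\rho^2\Gamma^2+T\rho^4F^2\big].
\]
\item If $F_m$ are uniformly bounded cylinder functions with $\hE|DF_m|^2\to0$, then $\Var_\hQ(F_m)\to0$.
\item Let $G$ be a cylinder function, which may also depend on $X_0$. The derivative in $x$ in a direction $w$ satisfies
\[
\nabla_w\big(p_T(x,y)\,\hE^T_{x,y}G\big)=p_T(x,y)\,\hE^T_{x,y}\Big[D_hG-G\,\frac{\nabla_w\varphi(x)}T-G\,\Xi\Big],
\]
where the random $h$ and $\Xi$ do not depend on $G$ and
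\[
h(0)=w,\quad h(T)=0,\quad\|h'\|_{L^2}\le\frac{C\rho|w|}{\sqrt T},\quad|\Xi|\le C\rho^2|w|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U^{(l)}\ge0$ be the left Riemann sum of $U$ with step $T/l$. By \eqref{eq-psi}, $U^{(l)}\to U$ in $L^1(\hQ)$. Since $b$ is non-decreasing, Lemma \ref{lem-dist} and \eqref{eq-hardy} give
\begin{equation}\label{eq-DU}
|\widetilde DU^{(l)}|\le C\sqrt T\rho^2.
\end{equation}
By Proposition \ref{prop-rep}(a), formulas \eqref{eq-bismut} and \eqref{eq-lsi} extend to bounded smooth functions whose gradient grows polynomially.

\noindent{\bf (a)}. Apply \eqref{eq-lsi} to $Fe^{-U^{(l)}/2}$, use \eqref{eq-damped} and \eqref{eq-DU}, and let $l\to\infty$.

\noindent{\bf (b)}. Let $\eta:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\chi_R:=\eta(U/R)\eta(\rho/R)$. On $\{U\le2R\}$ the density $\dd\hQ/\dd\hP$ is bounded. So the variance bound in \eqref{eq-lsi}, with \eqref{eq-lip}, \eqref{eq-damped} and \eqref{eq-DU}, gives
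\[
\limsup_{m\to\infty}\Var_\hQ(F_m\chi_R)\le CR^{-2}\,\hE_\hQ[\rho^4]\,\sup_m\|F_m\|_\infty^2.
\]
Let $R\to\infty$ and note that $\hQ(\chi_R\ne1)\to0$.

\noindent{\bf (c)}. By \eqref{eq-A}, the solution $h$ in \eqref{eq-bismut} satisfies $|h(t)|\le C|w|(T-t)/T$ and $|h'(t)|\le C\rho|w|/T$. The integrand of
\[
\Xi:=\int_0^T\frac{\langle\nabla\psi(X_t),\pt_th(t)\rangle}{T-t}\,\dd t
\]
is therefore bounded by $C\rho^2|w|/T$. Apply \eqref{eq-bismut} to $Ge^{-U^{(l)}}$ and let $l\to\infty$. The expectations and their derivatives converge locally uniformly in $x$, whence
\[
\nabla_w\hE_\hQ[Ge^{-U}]=\hE_\hQ\big[(D_hG-G\,\Xi)e^{-U}\big].
\]
Conclude by Proposition \ref{prop-rep}(b).
\end{proof}

\section{Proof of Theorem \ref{thm-positive}}\label{sec-positive}

The main task is to control functions carried by long paths. We say that $\hP$ has a \emph{gap at infinity} if there are $L_0,C_0<\infty$ such that
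\begin{equation}\label{eq-gap}
\hE F^2\le C_0\,\hE\Gamma^2
\end{equation}
for every $L\ge L_0$ and every test pair $(F,\Gamma)$ vanishing outside $\{L\le\rho\le4L\}$.

\subsection*{Auxiliary lemmas}
The potential $T\rho^4$ in Lemma \ref{lem-one}(a) is too large to give \eqref{eq-gap} directly. It becomes harmless on pieces of the path of duration about $T/\rho$. We therefore condition on a grid of times, as Eberle does in his local estimates \cite{Eberle03}, and treat the grid points by convexity.

\begin{lemma}\label{lem-short}
There is $T_0=T_0(n,K)>0$ such that $\hP^T_{x,y}$ has a gap at infinity for all $T\le T_0$ and all $x,y$.
\end{lemma}

\begin{proof}
Let $T\le1$, so that the constants $C$ below depend only on $n$ and $K$. For $N\ge2$ put $\tau:=T/N$, $t_j:=j\tau$ and
\[
d_j:=\sfd(X_{t_j},X_{t_{j+1}}),\qquad\ell_j:=1+\diam X([t_j,t_{j+1}]),\qquad\Lambda:=\sum_{j=0}^{N-1}\ell_j^2.
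\]
We have $\ell_j\le2\rho$ and $\Lambda\ge N$. Since $X_T=y$, we also have
\begin{equation}\label{eq-rho}
\rho\le\sum_j\ell_j\le\sqrt{N\Lambda}.
\end{equation}
Given the points $X_{t_j}$, the $N$ pieces of the path are independent bridges of duration $\tau$. In the first two steps it is enough to consider a cylinder function $F$ with $\Gamma=|DF|$.

\medskip\noindent\emph{Step 1: the pieces.}
Consider one bridge of duration $\tau$ whose endpoints are at distance $d$, and let $\ell$ be one plus its diameter. Combine the entropy inequality
\[
\hE_\hQ[YZ]\le\Ent_\hQ(Y)+\hE_\hQ[Y]\log\hE_\hQ e^Z
\]
with Proposition \ref{prop-rep}(a) and Lemma \ref{lem-one}(a). For this bridge we obtain
\[
\hE[F^2\ell^2]\le C\,\hE\big[(1+d^2+\tau^2\ell^4)F^2+\tau\ell^2|DF|^2\big].
\]
Apply this to each piece, conditionally on the rest of the path, and sum. Directions $h$ supported in different intervals $[t_j,t_{j+1}]$ are orthogonal, so the squared partial gradients add up to at most $|DF|^2$. Hence
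\begin{equation}\label{eq-step1}
\hE[F^2\Lambda]\le C\,\hE\Big[\Big(N+\sum_jd_j^2+\tau^2\rho^2\Lambda\Big)F^2+\tau\rho^2\Gamma^2\Big].
\end{equation}

\medskip\noindent\emph{Step 2: the grid points.}
For $\mathbf x=(x_1,\dots,x_{N-1})\in M^{N-1}$, with $x_0=x$ and $x_N=y$, define
\begin{gather*}
\mathcal E(\mathbf x):=\sum_j\frac{\sfd^2(x_j,x_{j+1})}{2\tau},\qquad
\pi(\mathbf x):=\frac{\prod_jp_\tau(x_j,x_{j+1})}{p_T(x,y)},\\
\mathcal M(\mathbf x):=\pi(\mathbf x)\,\hE[F^2\,|\,\mathbf x],\qquad
V(\mathbf x):=\big(\nabla\varphi(x_1),\dots,\nabla\varphi(x_{N-1})\big).
\end{gather*}
The function $\mathcal E$ is convex on $M^{N-1}$, and $V(\mathbf x)$ is the final velocity of the geodesic that goes from $(y,\dots,y)$ to $\mathbf x$ in unit time. Therefore
\begin{equation}\label{eq-convex}
\langle V,\nabla\mathcal E\rangle\ge\mathcal E-\frac{\sfd^2(x,y)}{2\tau}.
\end{equation}

To differentiate $\mathcal M$ in $x_i$ in the direction $w=\nabla\varphi(x_i)$, apply Lemma \ref{lem-one}(c) to the bridge on $[t_i,t_{i+1}]$ and to the time reversal of the bridge on $[t_{i-1},t_i]$. Both start at $x_i$. Stochastic parallel transport is compatible with time reversal, being the limit of transports along piecewise geodesic approximations. The two vector fields given by the lemma equal $w$ at time $t_i$. They glue to one direction $h_i$, which vanishes outside $(t_{i-1},t_{i+1})$. Sum over $i$, put $h:=\sum_ih_i$, and use $|\nabla\varphi(x_i)|\le\rho$. We get
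\[
\langle V,\nabla\mathcal M\rangle=-\mathcal M\langle V,\nabla\mathcal E\rangle+\pi\,\hE\big[2FD_hF-F^2\,\Xi\,\big|\,\mathbf x\big],
\]
where
\[
h(0)=h(T)=0,\qquad\|h'\|_{L^2}\le C\rho\sqrt{\Lambda/\tau},\qquad|\Xi|\le C\rho\Lambda.
\]
Integrate over $M^{N-1}$. The left-hand side becomes $-\int\mathcal M\operatorname{div}V$. The integration by parts is justified because $\pi$ has Gaussian decay and volumes grow at most exponentially. Moreover $\operatorname{div}V\le CN\rho\le C\rho\Lambda$. Using \eqref{eq-convex} and multiplying by $2\tau$, we find
\begin{equation}\label{eq-step2}
\hE\Big[F^2\sum_jd_j^2\Big]\le\sfd^2(x,y)\,\hE F^2+C\,\hE\big[\tau\rho\Lambda F^2+\rho\sqrt{\tau\Lambda}\,|F|\,\Gamma\big].
\end{equation}

\medskip\noindent\emph{Step 3: choice of the grid.}
Let the test pair $(F,\Gamma)$ vanish outside $\{L\le\rho\le4L\}$. Take $N:=\lceil\delta L\rceil$, with $\delta\in(0,1)$ to be chosen. For large $L$ we have $\max(2,\sfd^2(x,y))\le N\le2\delta L$. On $\{L\le\rho\le4L\}$, by \eqref{eq-rho},
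\[
\Lambda\ge L^2/N,\qquad N\le4\delta^2\Lambda,\qquad\tau\rho\le4T/\delta.
\]
Write $I:=\hE[F^2\Lambda]$ and $J:=\tau L^2\,\hE\Gamma^2$. Inserting \eqref{eq-step2} in \eqref{eq-step1} gives
\[
I\le C\Big(\delta^2+\frac T\delta+\frac{T^2}{\delta^2}\Big)I+C\sqrt{IJ}+CJ.
\]
Choose first $\delta$ and then $T_0$, both depending only on $n$ and $K$, so that the coefficient of $I$ on the right is at most $1/2$ for $T\le T_0$. Then $I\le CJ$. Since $\Lambda\ge L^2/N$ and $N\tau=T$, this gives $\hE F^2\le CT\,\hE\Gamma^2$.
\end{proof}

For arbitrary $T$ we use the other choice of $g$.

\begin{lemma}\label{lem-theta}
In cases (b) and (c) of Theorem \ref{thm-positive}, condition \eqref{eq-theta} holds.
\end{lemma}

\begin{proof}
\noindent{\bf Case (b)}. Since $\log\Theta$ is smooth, it is enough to work on $\{r\ge1\}$. Put $\nu:=\nabla r$ and $S:=\Hess r$. Then $S$ is bounded, $S\nu=0$, and $S\ge a$ on $\nu^\perp$. For a covariant $k$-tensor $Z$ with $k\ge1$, set
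\[
\mathcal LZ(v_1,\dots,v_k):=(\nabla_\nu Z)(v_1,\dots,v_k)+\sum_iZ(v_1,\dots,Sv_i,\dots,v_k).
\]
We claim that $Z$ is bounded as soon as $\mathcal LZ$ and all contractions of $Z$ with $\nu$ are bounded. Indeed, $\nu^\perp$ is parallel along rays and invariant under $S$. So the restriction $Z^\perp$ of $Z$ to $\nu^\perp$ satisfies $\partial_r|Z^\perp|\le-ka|Z^\perp|+C$, and it is bounded on the compact sphere $\{r=1\}$.

Differentiate $|\nabla r|^2=1$ respectively $k-1$ and $k$ times, and commute derivatives. For $k=3,4$ this expresses the contractions of $\nabla^kr$ with $\nu$, and the tensor $\mathcal L\nabla^kr$, as polynomials in $\nabla r,\dots,\nabla^{k-1}r$ and $\Rm,\dots,\nabla^{k-2}\Rm$. By the claim, $\nabla^3r$ is bounded, and then so is $\nabla^4r$.

Now $u:=\log\Theta$ solves
\[
\langle\nabla r,\nabla u\rangle=\Delta r-\frac{n-1}r.
\]
The right-hand side and its first two derivatives are bounded. The equation and its first derivative bound $\langle\nu,\nabla u\rangle$ and $\mathcal L\nabla u$, so $\nabla u$ is bounded. Its first and second derivatives then bound $\Hess u(\nu,\cdot)$ and $\mathcal L\Hess u$, so $\Hess u$ is bounded.

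\noindent{\bf Case (c)}. The function $u=\log\Theta$ is invariant under the stabilizer of $y$. On a maximal flat through $y$ it is given by
\[
u(H)=\sum_{\alpha>0}m_\alpha\log\frac{\sinh\alpha(H)}{\alpha(H)},
\]
where $\alpha$ runs over the positive roots and $m_\alpha$ is the multiplicity. Its Euclidean gradient and Hessian are bounded. At a regular point, the remaining eigenvalues of $\Hess u$ are $\alpha(\nabla u)\coth\alpha(H)$. By Weyl invariance, the bounded Lipschitz function $\alpha(\nabla u)$ vanishes on $\ker\alpha$. Hence $|\alpha(\nabla u)|\le C\min(1,|\alpha(H)|)$, and these eigenvalues are bounded too.
\end{proof}

The next lemma balances the weight $\rho^2$ against the Gaussian tail of $\rho$, as in \cite{CLW10}.

\begin{lemma}\label{lem-long}
If \eqref{eq-theta} holds, then $\hP^T_{x,y}$ has a gap at infinity for all $T$ and $x$.
\end{lemma}

\begin{proof}
Take $g=\frac12\log\Theta$ and let $(F,\Gamma)$ vanish outside $\{L\le\rho\le4L\}$. By Jensen's inequality, \eqref{eq-lsi} and \eqref{eq-damped},
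\[
\hE_\hQ[F^2]\,\log\frac1{\hQ(\rho\ge L)}\le\Ent_\hQ(F^2)\le CL^2\,\hE_\hQ\Gamma^2.
\]
By Proposition \ref{prop-rep}(a), the logarithm is at least $L^2/(16T)$ for large $L$. This is \eqref{eq-gap} for $\hQ$. Since $U$ is bounded, $\dd\hP/\dd\hQ$ is bounded above and away from zero, and \eqref{eq-gap} follows for $\hP$.
\end{proof}

\subsection*{Completion of the proof of Theorem \ref{thm-positive}}
It remains to combine the gap at infinity with uniform integrability and irreducibility, in the spirit of \cite{Aida98}.

\begin{proof}[Proof of Theorem \ref{thm-positive}]
By the three lemmas above, $\hP$ has a gap at infinity. For $L\ge L_0$ choose smooth functions $\chi_j$, $j\ge0$, on $[0,\infty)$ such that $\sum\chi_j^2=1$ and $\sum(\chi_j')^2\le C/L^2$. We take $\chi_0$ supported in $[0,2L]$, and $\chi_j$ supported in $[2^{j-1}L,2^{j+1}L]$ for $j\ge1$. Given a cylinder function $F$, apply \eqref{eq-gap} to $F\chi_j(\rho)$ for $j\ge1$ and sum. By \eqref{eq-lip},
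\[
\hE F^2\le\hE[F^2\chi_0(\rho)^2]+2C_0\,\hE|DF|^2+\frac{CC_0T}{L^2}\,\hE F^2.
\]
Fixing $L$ large enough, we obtain
\begin{equation}\label{eq-ims}
\hE F^2\le2\,\hE[F^2\chi_0(\rho)^2]+4C_0\,\hE|DF|^2.
\end{equation}

Suppose that \eqref{eq-PI} fails. There are then cylinder functions $F_m$ with $\hE F_m=0$, $\hE F_m^2=1$ and $\hE|DF_m|^2\to0$. Take $g=0$ and apply Lemma \ref{lem-one}(b) to $\arctan F_m$. Along a subsequence, $\arctan F_m$ converges to a constant in $\hQ$-probability, hence in $\hP$-probability. As $\hE F_m^2=1$, it follows that $F_m$ converges in probability to a finite constant $c$.

Put $Y_m:=(F_m-c)^2\chi_0(\rho)^2\,\dd\hP/\dd\hQ$. Then $Y_m\to0$ in $\hQ$-probability. The means $\hE_\hQ Y_m$ are bounded, and so are the entropies $\Ent_\hQ(Y_m)$, by Lemma \ref{lem-one}(a). Thus $(Y_m)$ is uniformly integrable and $\hE_\hQ Y_m\to0$. Now \eqref{eq-ims} gives $1+c^2=\hE(F_m-c)^2\to0$, a contradiction.
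\end{proof}

\section{Proof of Theorem \ref{thm-negative}}\label{sec-negative}

It is enough to treat $n=3$. In higher dimension, take the product with $\R^{n-3}$ and test functions that depend only on the first factor. In this section constants $C$ may depend on the manifold, but not on the radius $R$ introduced below.

\subsection*{A family of metrics}
Let $q:\CC\to[0,\infty)$ be smooth and bounded, with all derivatives bounded. For $\lambda\ge1$ put $k:=\lambda+q$ and equip $M:=\CC\times\R$ with the metric
\begin{equation}\label{eq-metric}
f(\zeta,z)^2\,|\dd\zeta|^2+\dd z^2,\qquad f(\zeta,z):=\cosh\big(k(\zeta)z\big).
\end{equation}
The base point is $o:=(0,0)$.

\begin{lemma}\label{lem-curv}
For large $\lambda$, the metric \eqref{eq-metric} is Cartan--Hadamard, and $\Rm$ and all its covariant derivatives are bounded.
\end{lemma}

\begin{proof}
The metric dominates the Euclidean one, so it is complete. Put $\sigma:=\log f$ and consider the orthonormal frame $e_1=f^{-1}\partial_1$, $e_2=f^{-1}\partial_2$, $e_3=\partial_z$. Its structure functions are, up to sign, $\sigma_z=k\tanh(kz)$ and $f^{-1}\partial_i\sigma$. They are bounded, and so are all their iterated frame derivatives: derivatives in $\zeta$ produce powers of $z$, but come with a factor $f^{-1}\le2e^{-\lambda|z|}$. This bounds $\Rm$ and its derivatives.

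The level sets of $z$ are umbilic with principal curvature $\sigma_z$. By the Riccati, Gauss and Codazzi equations, the curvature operator equals $-k^2\mathrm{Id}$ on the block spanned by $e_1\wedge e_3$ and $e_2\wedge e_3$. Its diagonal entry at $e_1\wedge e_2$ is $-\sigma_z^2-f^{-2}\Delta_\zeta\sigma$, and its off-diagonal block has norm $f^{-1}|\nabla_\zeta\sigma_z|$. It is therefore non-positive if
\[
k^2\big(\sigma_z^2+f^{-2}\Delta_\zeta\sigma\big)\ge|\nabla_\zeta\sigma_z|^2.
\]
With $s=kz$ we have
\begin{gather*}
\Delta_\zeta\sigma=\frac{\Delta k}k\,s\tanh s+\frac{|\nabla k|^2}{k^2}\,s^2\sech^2s,\\
\nabla_\zeta\sigma_z=(\tanh s+s\sech^2s)\,\nabla k.
\end{gather*}
As $|s|\sech^2s\le|\tanh s|$, it suffices that $k^4-k|\Delta q|\ge4|\nabla q|^2$. This holds for large $\lambda$.
\end{proof}

The Laplacian of \eqref{eq-metric} is
\[
\Delta=f^{-2}\Delta_\zeta+\partial_z^2+2\sigma_z\partial_z,
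\]
and the distance from $(\zeta,z)$ to $o$ lies between $(|\zeta|^2+z^2)^{1/2}$ and $|\zeta|+|z|$.

\subsection*{A physical interpretation}
This paragraph only motivates the choice of $q$. The plane $\{z=0\}$ is flat and totally geodesic. For a path that runs along it at a high speed $v$, the coordinate $z$ behaves like a harmonic oscillator of frequency $vk(\zeta)$. Its ground state energy $vk(\zeta)/2$ acts as a potential on the plane. A circle run through in unit time has acceleration $2\pi v$, whatever its radius. So a ridge of $k$ with slope $4\pi$ can keep a circle of any size from shrinking.

\subsection*{The ridges}
Fix a smooth $w:\R\to[0,\infty)$ supported in $(-5,5)$ such that
\begin{equation}\label{eq-w}
\begin{aligned}
w(u)&=4\pi(2-u)&&\text{for }|u|\le1,\\
w(u)&\ge4\pi(2-u)+4\cdot\one_{[-3,-2]}(u)&&\text{for }u\ge-4.
\end{aligned}
\end{equation}
Let $R_1:=100$, $R_{m+1}:=R_m^4$ and
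\[
\alpha_m:=R_m^{-1/4},\qquad c_m:=R_me^{i\alpha_m},\qquad u_m(\zeta):=|\zeta-c_m|-R_m.
\]
All the circles $\{u_m=0\}$ pass through $0$. Let $Z$ be the set of points at which $|u_m|<6$ for at least two indices $m$. Choose a smooth $\chi:\CC\to[0,1]$ with bounded derivatives, equal to $1$ within distance $1$ of $Z$ and to $0$ at distance at least $2$ from $Z$. Set
\[
q:=\chi\max w+(1-\chi)\sum_mw(u_m),
\]
the second term being read as zero where $\chi=1$. Near a point outside $Z$ the sum has at most one non-zero term. So $q$ is smooth and bounded, with bounded derivatives. Moreover
\begin{equation}\label{eq-q}
\begin{aligned}
q&\ge w(u_m)&&\text{everywhere,}\\
q&=w(u_m)&&\text{where }|u_l|\ge8\text{ for all }l\ne m.
\end{aligned}
\end{equation}
Fix $\lambda$ so large that Lemma \ref{lem-curv} applies, $\lambda\ge128\pi^2$ and $\lambda^2\ge2\max|w'|$. This defines $M$. We write $\hP=\hP^1_{o,o}$.

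From now on $m$ is large and is dropped from the notation. Put
\[
v:=2\pi R,\qquad k_0:=\lambda+8\pi,\qquad\eps:=v^{-2},\qquad t_*:=1-\eps.
\]
The curve $\gamma(t):=c-ce^{2\pi it}$ runs through the circle $\{u=0\}$ at speed $v$. Call $t\in[0,1]$ \emph{exceptional} if $|u_l(\gamma(t))|<9$ for some $l\ne m$. We claim that
\begin{equation}\label{eq-exc}
\text{the exceptional times have measure }O(v^{-3/4}).
\end{equation}
If $l<m$, the condition forces $|\gamma(t)|\le2R^{1/4}+9$. If $l>m$, then $\alpha_l\le1/R$ and $R_l\ge R^4$, so $u_l(\zeta)=-\operatorname{Re}\zeta+O(1)$ for $|\zeta|\le2R$, uniformly in $l$. The condition then forces $|\cos\alpha-\cos(\alpha+2\pi t)|\le C/R$, which holds on a set of measure $O(1/(R\alpha))$. This proves \eqref{eq-exc}.

\subsection*{Auxiliary lemmas}
Let $u_*:=\min_{t\le t_*}u(X_t)$. On $\{u_*>-4\}$, let $\theta_t$ be the continuous polar angle of the $\zeta$-component of $X_t$ around $c$, with $\theta_0=0$. Consider the events
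\begin{align*}
\mathcal A&:=\{u_*\ge-3,\ |\theta_{t_*}-2\pi|\le\pi/2\},\\
\mathcal B&:=\{u_*>-4,\ |\theta_{t_*}-2\pi|<\pi\}.
\end{align*}
Loops in $\mathcal A$ wind once around the ridge. We show that $\mathcal B\setminus\mathcal A$ is a bottleneck.

\begin{lemma}\label{lem-upper}
For large $m$,
\[
\hP(\mathcal B\setminus\mathcal A)\le Cv^3\exp\Big(-\frac{v^2+k_0v}2-\frac{\sqrt v}2\Big).
\]
\end{lemma}

\begin{proof}
Fix a smooth $\beta$ with $|\beta'|\le1$, equal to $1/2$ on $(-\infty,-3]$ and to $0$ on $[-2,\infty)$. Put $j:=\lambda+w(u)$, so that $j\le k$ by \eqref{eq-q}. On the universal cover of $\{u>-4\}$ define, for $\kappa\in\{0,1\}$,
\[
S_\kappa:=vR\theta-v\,a(j,z)+\kappa\sqrt v\,\beta(u),\qquad a(j,z):=\frac{1-\sech(jz)}j.
\]
We first prove that
\begin{equation}\label{eq-super}
\tfrac12\Delta e^{S_\kappa}\le E\,e^{S_\kappa},\qquad E:=\frac{v^2-k_0v}2+C.
\end{equation}
Write $S=S_\kappa$ and $b:=\tanh^2(jz)$. Elementary computations give
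\begin{gather*}
a_z^2=b(1-b),\qquad\sigma_za_z\ge0,\qquad a_{zz}\ge j(1-3b),\\
|a_j|\le b/j^2,\qquad|a_{jj}|\le Cb.
\end{gather*}
The derivatives in $z$ therefore contribute
\[
S_z^2+S_{zz}+2\sigma_zS_z\le v^2b(1-b)-vj+Cvb.
\]
For the derivatives in $\zeta$, note that $\theta$ is harmonic, that $\nabla\theta\perp\nabla u$, and that $\lambda^2\ge2|w'|$. For large $v$ this gives
\[
|\nabla_\zeta S|^2+\Delta_\zeta S\le\frac{v^2R^2}{(R+u)^2}+\frac{v^2b^2}2+Cvb+3v\,\one_{[-3,-2]}(u).
\]
With $\bar u:=\min(u,2)$, the first term on the right is at most $v^2-4\pi v\bar u+C$. Also $f^{-2}\le1-b$, because $j\le k$. Adding the two contributions, we get
\[
e^{-S}\Delta e^S\le v^2-v\big(j+4\pi\bar u-3\cdot\one_{[-3,-2]}(u)\big)-\frac{v^2b^2}2+Cvb+C.
\]
The bracket is at least $k_0$ by \eqref{eq-w}, and $-v^2b^2/2+Cvb$ is bounded from above. This proves \eqref{eq-super}.

Under $\hW$, the processes $\exp(S_\kappa(X_t)-Et)$, killed when $u$ reaches $-4$, are thus supermartingales started at $1$. Use $\kappa=1$ until $u$ first reaches $-3$, and $\kappa=0$ afterwards. At the switching time $S_1=S_0+\sqrt v/2$, so optional stopping gives
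\begin{equation}\label{eq-stop}
\hE_\hW\big[e^{S_0(X_{t_*})};\ -4<u_*\le-3\big]\le e^{E-\sqrt v/2}.
\end{equation}

Let $d:=\sfd(X_{t_*},o)$. On $\mathcal B$ we have $R|\theta_{t_*}-2\pi|\le Cd$, and $a\le|z|\le d$ at time $t_*$. Hence $S_0(X_{t_*})\ge v^2-Cvd$. By Proposition \ref{prop-rep}(c),
\[
p_\eps(X_{t_*},o)\le v^3e^{-v^2d^2/2}\le Cv^3e^{S_0(X_{t_*})-v^2}\qquad\text{on }\mathcal B.
\]
With \eqref{eq-stop}, this gives the stated bound for $\hP(\mathcal B\cap\{u_*<-3\})$. On the rest of $\mathcal B\setminus\mathcal A$ we have $\pi/2<|\theta_{t_*}-2\pi|<\pi$, so $d\ge R$. This part has probability at most $Cv^3e^{-v^2R^2/2}$, which is smaller.
\end{proof}

\begin{lemma}\label{lem-lower}
For large $m$,
\[
\hP(\mathcal A)\ge\exp\Big(-\frac{v^2+k_0v}2-\frac{\sqrt v}4-Cv^{1/4}\Big).
\]
\end{lemma}

\begin{proof}
We steer the path along $\gamma$ and estimate the entropic cost. Put $\mu:=\sqrt v/4$ and $s_t:=1/(1-t)$. Let $\widehat\hW$ be the law on $[0,t_*]$ of $X_t=(\gamma(t)+\xi_t,z_t)$, where $\xi_0=0$, $z_0=0$ and
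\[
\dd\xi_t=f(X_t)^{-1}\dd B_t-(\mu+s_t)\xi_t\,\dd t,\qquad
\dd z_t=\dd B'_t-(k_0v+s_t)z_t\,\dd t.
\]
Here $B$ and $B'$ are independent Brownian motions in $\CC$ and $\R$. Denote the expectation by $\widehat\hE$.

The process $z$ is centred Gaussian and independent of $B$. Since $f\ge1$, comparison in the differential equations for the second moments gives
\begin{equation}\label{eq-mom}
\widehat\hE z_t^2\le\frac1{2k_0v+s_t},\qquad\widehat\hE[\xi_t\,|\,z]=0,\qquad\widehat\hE\big[|\xi_t|^2\,\big|\,z\big]\le\frac2{2\mu+s_t},
\end{equation}
where we condition on the whole path $z$. By It\^o's formula, the drift of $\exp(\mu|\xi_t|^2/2)$ is at most $\mu$. Hence
\begin{equation}\label{eq-tube}
\widehat\hW(\mathcal A^c)\le\widehat\hW\Big(\sup_{t\le t_*}|\xi_t|\ge1\Big)\le(1+\mu)e^{-\mu/2}.
\end{equation}

By Girsanov's theorem, the relative entropy on $[0,t_*]$ satisfies
\[
2H(\widehat\hW\,|\,\hW)=\int_0^{t_*}\widehat\hE\Big[f^2\big|\gamma'-(\mu+s_t)\xi_t\big|^2+\big((k_0v+s_t)z_t+\sigma_z\big)^2\Big]\dd t.
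\]
We use \eqref{eq-mom} and the inequality $(p+s)^2/(2p+s)\le p/2+s$. Since $|\sigma_z|\le C|z|$, the second term has expectation at most
\begin{equation}\label{eq-costz}
\frac{k_0v}2+s_t+C.
\end{equation}
For the first term, write $f^2=1+\sinh^2(kz)$ and note that $\sinh^2(kz)\le k^2z^2+Cz^4e^{C|z|}$. Its expectation is then at most
\begin{equation}\label{eq-costxi}
v^2+\mu+v^2\,\widehat\hE[k^2z_t^2]+C(v^{1/4}+s_t).
\end{equation}

We always have $v^2\,\widehat\hE[k^2z_t^2]\le Cv$. By \eqref{eq-exc}, the exceptional times thus contribute $O(v^{1/4})$ to the integral of this quantity. Let $t$ be non-exceptional, and let $e$ be the outer unit normal to the circle at $\gamma(t)$. If $|\xi_t|\le1$, then \eqref{eq-w}, \eqref{eq-q} and the convexity of $u$ give
\[
k=k_0-4\pi u\le k_0-4\pi\langle\xi_t,e\rangle\le|k_0e-4\pi\xi_t|.
\]
The event $|\xi_t|>1$ is negligible by \eqref{eq-tube}. So, by \eqref{eq-mom} and $k_0\ge128\pi^2$,
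\[
v^2\,\widehat\hE[k^2z_t^2]\le\frac v{2k_0}\Big(k_0^2+\frac{16\pi^2}\mu\Big)+C\le\frac{k_0v}2+\frac{\sqrt v}4+C.
\]
Insert this in \eqref{eq-costxi}, add \eqref{eq-costz}, and use $\int_0^{t_*}s_t\,\dd t=2\log v$. We obtain
\begin{equation}\label{eq-H}
H(\widehat\hW\,|\,\hW)\le\frac{v^2+k_0v}2+\frac{\sqrt v}4+Cv^{1/4}.
\end{equation}

Next, $|\gamma(t_*)|\le v\eps=\sqrt\eps$, so $\widehat\hE\,\sfd^2(X_{t_*},o)\le C\eps$ by \eqref{eq-mom}. Proposition \ref{prop-rep}(c) then gives $-\widehat\hE\log p_\eps(X_{t_*},o)\le C$. Therefore \eqref{eq-H} also holds for $H(\widehat\hW\,|\,\hP)$, with $\hP$ restricted to $[0,t_*]$. Finally, the entropy inequality gives
\[
\widehat\hW(\mathcal A)\log\frac1{\hP(\mathcal A)}\le H(\widehat\hW\,|\,\hP)+\log2,
\]
and $\widehat\hW(\mathcal A)\ge1-v^{-2}$ for large $v$ by \eqref{eq-tube}. The lemma follows.
\end{proof}

\subsection*{Completion of the proof of Theorem \ref{thm-negative}}

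\begin{proof}[Proof of Theorem \ref{thm-negative}]
Fix smooth functions $\eta_1,\eta_2:\R\to[0,1]$ as follows. The function $\eta_1$ is $1$ near $[-3,\infty)$ and $0$ near $(-\infty,-4]$. The function $\eta_2$ is $1$ near $[-\pi/2,\pi/2]$ and has compact support in $(-\pi,\pi)$. Put
\[
F:=\eta_1(u_*)\,\eta_2(\theta_{t_*}-2\pi)\quad\text{on }\{u_*>-4\},\qquad F:=0\quad\text{elsewhere.}
\]
The projection $(\zeta,z)\mapsto\zeta$ is $1$-Lipschitz, so $\lip F\le C\one_{\mathcal B\setminus\mathcal A}$. The path space is geodesic for the uniform distance, so $F$ is Lipschitz. By \eqref{eq-lip}, a Poincar\'e inequality for $\hP$ would give
\[
\Var_\hP(F)\le C\,\hP(\mathcal B\setminus\mathcal A)
\]
with $C$ independent of $m$.

Paths in $\mathcal B$ reach distance $R$ from $o$, so $\hP(\mathcal B)\le1/2$ for large $m$. Since $F=1$ on $\mathcal A$ and $F=0$ outside $\mathcal B$, the Cauchy--Schwarz inequality gives $\Var_\hP(F)\ge\hP(\mathcal A)/2$. But Lemmas \ref{lem-upper} and \ref{lem-lower} show that
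\[
\frac{\hP(\mathcal B\setminus\mathcal A)}{\hP(\mathcal A)}\le Cv^3\exp\Big(-\frac{\sqrt v}4+Cv^{1/4}\Big),
\]
which tends to zero as $m\to\infty$. This is a contradiction.
\end{proof}

\section{Final remarks and comments}\label{sec-remarks}

\subsection*{The obstruction}
In Eberle's examples \cite{Eberle02} the bottlenecks surround iterates of a closed geodesic, so they are visible in the energy functional. Here the energy has no critical point besides the constant loop. The bottlenecks come from the term $k_0v/2$ in Lemmas \ref{lem-upper} and \ref{lem-lower}, which is of lower order than the energy $v^2/2$.

\subsection*{Other manifolds}
The proof of Theorem \ref{thm-positive} gives the inequality for all $T$ whenever \eqref{eq-bg} and \eqref{eq-theta} hold. These conditions are stable under products, so they cover products of the manifolds in cases (b) and (c). It also follows that \eqref{eq-theta} fails, with $y=o$, on the manifold of Section \ref{sec-negative}.

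\subsection*{What is not proved}
The last step of Section \ref{sec-positive} argues by contradiction and gives no explicit constant in \eqref{eq-PI}. The counterexample uses three dimensions and a function $q$ which is not periodic. We do not know whether the inequality can fail for large $T$ on a Cartan--Hadamard surface of bounded geometry, or on the universal cover of a closed non-positively curved manifold.

\end{document}
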